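\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corol}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\cN{\mathcal{N}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\title{A Star-Shaped Obstacle That Traps Neumann Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a star-shaped obstacle in $\RR^d$, $d\geq2$, arbitrarily close to a ball, whose boundary is $C^{1,\alpha}$ for all $\alpha<2/3$ and smooth except at one point. Its exterior Neumann Laplacian has quasi-modes of infinite order concentrating at that point. Thus Morawetz's estimates for star-shaped obstacles do not extend from the Dirichlet to the Neumann condition, even with a polynomial loss. The same holds for Maxwell's equations outside a perfect conductor.
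\end{abstract}
\maketitle

\section{Introduction}

Let $K\subset\RR^d$, $d\geq 2$, be a compact obstacle with connected complement $\Omega$, and let $P$ be the operator $-\Delta$ on $\Omega$ with the Dirichlet or the Neumann condition. For $k>0$ and $f$ of compact support, write $R(k)f$ for the outgoing solution of
\begin{equation*}
(P-k^2)u=f .
\end{equation*}
When waves escape from the obstacle, one expects the non-trapping estimate
\begin{equation}
\label{NT}
\|\chi R(k)\chi\|_{L^2\to L^2}\leq \frac{C}{k},\qquad k\geq 1,\quad \chi\in C_0^\infty(\RR^d).
\end{equation}
It is the high-frequency ingredient of local energy decay for the wave equation and of local smoothing for the Schr\"odinger equation (see \cite{BGT}). It is known in the following situations.
\begin{itemize}
\item The condition is Dirichlet and $K$ is star-shaped. This goes back to Morawetz \cite{M1}. Chandler-Wilde and Monk \cite{CM} showed that no regularity of $K$ is needed.
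\item The condition is Dirichlet or Neumann, and $K$ is smooth and traps no ray \cite{MS,V}. This covers smooth strictly star-shaped obstacles. Non-trapping polygons are treated in \cite{BW}.
\item The condition is Neumann and $K$ is regular and strictly convex, by a multiplier method \cite{M2}; see also \cite{S}.
\end{itemize}
Without a geometric hypothesis, the Dirichlet resolvent of a rough obstacle can grow arbitrarily fast, as recently shown by Sadeghi and Chandler-Wilde \cite{SC}.

These works leave open whether Morawetz's theorem holds for the Neumann condition: does (\ref{NT}) hold outside every star-shaped Lipschitz, or $C^1$, obstacle? The billiard gives no reason to doubt it, since $X\cdot\xi$ increases along each broken ray, whatever the boundary condition. But the boundary term produced by Morawetz's multiplier, which is $\int (X\cdot\nu)|\partial_\nu u|^2$ in the Dirichlet case, becomes $\int (X\cdot\nu)(k^2|u|^2-|\nabla_{\rm tan}u|^2)$ and has no sign. To our knowledge, neither a polynomial bound nor a counterexample was available.

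In this paper we answer the question in the negative, in all dimensions and well above the Lipschitz class. From now on $P$ is the Neumann Laplacian.

\begin{theo}
\label{main}
Let $\Omega_0\subset\RR^d$, $d\geq2$, be a domain with smooth compact boundary. Let $p\in\partial\Omega_0$, $0<\beta<2/3$ and $\kappa>0$. There exist:
\begin{itemize}
\item a diffeomorphism $\Phi$ of $\RR^d$, fixing $p$ and equal to the identity outside $B(p,\kappa)$, such that
\begin{equation}
\label{Phi}
\Phi\in\bigcap_{\alpha<2/3}C^{1,\alpha},\qquad \|\Phi-{\rm Id}\|_{C^{1,\beta}}<\kappa,
\end{equation}
and such that the boundary of $\Omega=\Phi(\Omega_0)$ is $C^\infty$ away from $p$;
\item an increasing sequence $k_n\to+\infty$;
\item real functions $u_n\in C_0^\infty(\overline\Omega\setminus\{p\})$, whose supports shrink to $p$;
\end{itemize}
such that
\begin{gather}
\label{equation}
-\Delta u_n-k_n^2u_n=f_n\ \text{ in }\Omega,\qquad \partial_\nu u_n=0\ \text{ on }\partial\Omega,\\
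\label{norms}
\|u_n\|_{L^2(\Omega)}=1,\qquad \forall N,\ \ \|f_n\|_{L^2(\Omega)}=O(k_n^{-N}).
\end{gather}
\end{theo}

If $\Omega_0$ is the exterior of the unit ball and $\kappa$ is small, the outer normal of $K=\RR^d\setminus\Omega$ is uniformly close to $X/|X|$. So $K$ is star-shaped with respect to every point of $B(0,1/2)$.

\begin{corol}
Let $\Omega$ be the exterior of this star-shaped obstacle, and let $\chi\in C_0^\infty(\RR^d)$ be equal to $1$ near $p$. Then:
\begin{itemize}
\item (no polynomial resolvent bound)
\begin{equation}
\label{c1}
\forall N,\quad k_n^{-N}\|\chi R(k_n)\chi\|_{L^2\to L^2}\longrightarrow+\infty;
\end{equation}
\item (no polynomial local decay, whatever the loss of derivatives)
\begin{equation}
\label{c2}
\forall a>0,\ \forall\sigma\geq0,\quad \sup_{t\geq1}\ t^a\,\big\|\chi\cos(t\sqrt P)(1+P)^{-\sigma}\chi\big\|_{L^2\to L^2}=+\infty;
\end{equation}
\item (no local smoothing and no Strichartz estimate) if $T>0$, and $\mathcal X$ is $H^\sigma(\Omega)$ with $\sigma>0$ or $L^q(\Omega)$ with $q>2$, then
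\begin{equation}
\label{c3}
\sup_{\|u\|_{L^2}=1}\ \int_0^T\|\chi e^{-itP}u\|_{\mathcal X}\,dt=+\infty.
\end{equation}
\end{itemize}
Let now $\Omega$ be any domain given by Theorem \ref{main}, for instance a perturbed ball, and let $\omega\subset\Omega$ be open with $p\notin\overline\omega$. Then:
\begin{itemize}
\item (no observability, whatever the loss of derivatives)
\begin{equation}
\label{c4}
\forall T>0,\ \forall \sigma\geq0,\quad
\inf_{u\neq0}\ \frac{\|\cos(t\sqrt P)u\|_{L^2(]0,T[\times\omega)}}{\|(1+P)^{-\sigma}u\|_{L^2(\Omega)}}=0.
\end{equation}
\end{itemize}
\end{corol}

The same construction applies to electromagnetic waves outside a perfect conductor.

\begin{theo}
\label{maxwell}
Let $0<\beta<2/3$. There is a star-shaped solid of revolution $K\subset\RR^3$, arbitrarily $C^{1,\beta}$-close to the unit ball, whose boundary is $C^{1,\alpha}$ for all $\alpha<2/3$ and smooth away from the equator, with the following property. For a sequence $k_n\to+\infty$ there are smooth divergence-free fields $E_n,H_n$ on $\overline{\RR^3\setminus K}$, supported in a fixed ball, such that $\nu\times E_n=0$ and $\nu\cdot H_n=0$ on $\partial K$, $\|H_n\|_{L^2}=1$, and
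\begin{equation*}
\curl H_n+ik_nE_n=0,\qquad \forall N,\ \ \|\curl E_n-ik_nH_n\|_{L^2}=O(k_n^{-N}).
\end{equation*}
\end{theo}

\begin{remarks}\leavevmode
\begin{itemize}
\item Outside the obstacle of the corollary, the Dirichlet resolvent satisfies (\ref{NT}), by \cite{CM}. The trapping is due to the boundary condition alone.

\item Keeping only one term of the series (\ref{sum}) below, one gets smooth obstacles, arbitrarily $C^{1,\beta}$-close to the ball, with $\|\chi R(k)\chi\|\geq k^N$ at some $k\geq N$. So in the smooth case the constant in (\ref{NT}) is not controlled by the $C^{1,\beta}$ geometry of $K$.

\item In a smooth bounded domain, the complement of a small neighbourhood of $p$ satisfies the geometric control condition of \cite{BLR}. By (\ref{c4}), observability from such a set is lost for Neumann waves in $C^{1,\alpha}$ domains, $\alpha<2/3$.

\item The scheme of the proof is that of Duyckaerts \cite{D}, who disproved smoothing and Strichartz estimates for a potential with one pole. One prescribes a rapidly decaying profile, lets the equation dictate the well which holds it, and cuts off at a logarithmic distance. Copies of increasing frequency are then placed in disjoint regions accumulating at a point. Castro and Zuazua \cite{CZ} used a similar scheme for H\"older coefficients. Here the equation has no coefficient to adjust, and the well must be made out of the boundary.

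\item Several other ingredients are classical. Periodic Neumann surfaces and corrugated conductors guide surface waves \cite{BS,LM,PMG}. Concave boundaries carry whispering gallery modes \cite{BB}. A Bragg grating whose amplitude changes sign confines a mode \cite{HS}. McIver \cite{Mc} obtained trapped water waves by choosing the solution first and the boundary afterwards. Our well is a Bragg grating acting on a gallery mode. The gallery mode is thin, so a very shallow grating suffices to stop it.

\item We do not know whether the exponent $2/3$ is optimal. The following heuristic, which is not used below, suggests that it is. A corrugation of slope $\delta$ at the scale $1/k$ acts like a Robin coefficient of size $k\delta$. The Neumann-to-Dirichlet map of a smooth non-trapping obstacle is $O(k^{-1/3})$ on $L^2$ \cite{BSW}. So such a corrugation should be harmless when $\delta\ll k^{-2/3}$.
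\end{itemize}
\end{remarks}

The operator $P$ is defined by the form $\int_\Omega|\nabla u|^2$ on $H^1(\Omega)$. The boundary is smooth near the support of $u_n$, so Green's formula gives $u_n\in D(P)$ and $(P-k_n^2)u_n=f_n$.

We deduce the corollary from Theorem \ref{main} in section \ref{sec cor}. Both theorems are proved in section \ref{sec theo}.

\section{Proof of the corollary}
\label{sec cor}

Take $n$ so large that $\chi=1$ on $\supp u_n$. Having compact support, $u_n$ is outgoing. Hence $u_n=\chi R(k_n)\chi f_n$, and (\ref{c1}) follows from (\ref{norms}).

For the other statements we use the spectral theorem: if $F$ is bounded and Lipschitz on $[0,+\infty[$,
\begin{equation}
\label{lip}
\|F(P)u_n-F(k_n^2)u_n\|_{L^2}\leq {\rm Lip}(F)\,\|f_n\|_{L^2}.
\end{equation}

The function $E\mapsto\cos(t\sqrt E)(1+E)^{-\sigma}$ has Lipschitz constant at most $t^2+\sigma$. Fix $M\geq1$ with $aM>2\sigma$, and choose $t_n\in[k_n^M,2k_n^M]$ with $\cos(t_nk_n)=1$. By (\ref{lip}) and (\ref{norms}), for large $n$,
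$$\big\langle\chi\cos(t_n\sqrt P)(1+P)^{-\sigma}\chi u_n,u_n\big\rangle\geq\tfrac12(1+k_n^2)^{-\sigma}.$$
After multiplication by $t_n^a$ the right-hand side tends to infinity, which gives (\ref{c2}).

Suppose that the supremum in (\ref{c3}) is finite. Then there are $t_n\in[0,T]$ such that $g_n=\chi e^{-it_nP}u_n$ is bounded in $\mathcal X$. By (\ref{lip}), $g_n-e^{-it_nk_n^2}u_n\to0$ in $L^2$, so $\|g_n\|_{L^2(\supp u_n)}\to1$. In both cases $\mathcal X$ embeds locally in some $L^q$ with $q>2$. H\"older's inequality then gives
$$\|g_n\|_{L^2(\supp u_n)}\leq C\,|\supp u_n|^{\frac12-\frac1q}\longrightarrow0,$$
a contradiction.

Finally, $u_n$ vanishes on $\omega$ for large $n$. By (\ref{lip}), the numerator in (\ref{c4}) for $u=u_n$ is at most $T^{5/2}\|f_n\|_{L^2}$, while the denominator is at least $\frac12(1+k_n^2)^{-\sigma}$. This proves (\ref{c4}).

\section{Proof of the theorems}
\label{sec theo}

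We first build one well on the inner side of a circular cylinder. Near the origin of $\RR^d$ we use coordinates $(x,y)$, with $x=(x_1,x')\in\RR\times\RR^{d-2}$, defined by
\begin{equation}
\label{chart}
X=\big((1-y)\sin x_1,\ x',\ 1-(1-y)\cos x_1\big).
\end{equation}
The Euclidean metric is $(1-y)^2dx_1^2+|dx'|^2+dy^2$, and $\{y>0\}$ is the region $X_d>1-\sqrt{1-X_1^2}$. In view of Theorem \ref{maxwell}, we allow a smooth weight $w>0$ and set
\begin{equation}
\label{Deltaw}
\Delta_w=w^{-1}\dive(w\nabla\,\cdot\,)=\partial_y^2+(1-y)^{-2}\partial_{x_1}^2+\Delta_{x'}+B^x\cdot\nabla_x+B^y\partial_y .
\end{equation}
The coefficients $B^x=(B^1,\dots,B^{d-1})$ and $B^y$ are smooth and real. All $L^2$ norms are taken with respect to $w\,dX$. On a surface $y=\eta(x)$, the Neumann condition reads $\cN_\eta u=0$, where
\begin{equation}
\label{Neta}
\cN_\eta u=\Big[\partial_yu-(1-y)^{-2}\,\partial_{x_1}\eta\,\partial_{x_1}u-\nabla_{x'}\eta\cdot\nabla_{x'}u\Big]_{y=\eta(x)} .
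\end{equation}

Fix an integer $m\geq2$. All the scales are powers of one small parameter $\eps$:
\begin{gather*}
\lambda=\eps^{-3m},\qquad \delta=\eps^{2m-1}=\lambda^{-2/3}\eps^{-1},\\
\phi=\lambda x_1,\qquad s=x/\eps,\qquad Y=\lambda^{2/3}y,\qquad Z=\lambda y .
\end{gather*}
The quasi-mode will have length about $\eps$ and thickness about $\lambda^{-2/3}$. The corrugation will have period $\pi/\lambda$ and slope about $\delta$.

Let $-a_1$ be the first zero of ${\rm Ai}'$, and set
$$\mu=2^{2/3}a_1,\qquad A(Y)=\frac{{\rm Ai}(2^{1/3}Y-a_1)}{{\rm Ai}(-a_1)},\qquad G(s)=e^{-|s|^2},\qquad k^2=\lambda^2+\mu\lambda^{4/3}.$$
Then
\begin{equation}
\label{airy}
A''=(2Y-\mu)A,\quad A(0)=1,\quad A'(0)=0,\quad |A|+|A'|\leq Ce^{-cY^{3/2}}\ \ (Y\geq0).
\end{equation}
The prescribed profile is $2\cos\phi\;G(s)A(Y)$. The corrugation will also excite the harmonics $e^{ij\phi}$, $j\geq3$ odd, which are evanescent. We put $\kappa_j=\sqrt{j^2-1}$ and
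$$L_1=\partial_Y^2-(2Y-\mu),\qquad L_j=\partial_Z^2-\kappa_j^2\quad(j\geq3).$$
From (\ref{Deltaw}) we get
\begin{align}
\label{int1}
(\Delta_w+k^2)\big(e^{i\phi}v(s,Y)\big)&=\lambda^{4/3}e^{i\phi}\,(L_1+\eps^{m-1}Q_1)v,\\
\label{intj}
(\Delta_w+k^2)\big(e^{ij\phi}v(s,Z)\big)&=\lambda^{2}e^{ij\phi}\,(L_j+\eps Q_j)v,\qquad j\geq 3.
\end{align}
Here, with $x=\eps s$ and $y=\eps^{2m}Y$,
\begin{multline*}
\eps^{m-1}Q_1=\Big[2Y-\eps^{-2m}\big((1-y)^{-2}-1\big)\Big]+(1-y)^{-2}\big(2i\eps^{m-1}\partial_{s_1}+\eps^{4m-2}\partial_{s_1}^2\big)\\
+\eps^{4m-2}\Delta_{s'}+i\eps^mB^1+\eps^{4m-1}B^x\cdot\nabla_s+\eps^{2m}B^y\partial_Y ,
\end{multline*}
the first bracket being $\eps^{2m}Y^2$ times a smooth function of $y$. With $x=\eps s$ and $y=\eps^{3m}Z$,
\begin{multline*}
\eps Q_j=j^2+(1-y)^{-2}\big(ij+\eps^{3m-1}\partial_{s_1}\big)^2+\mu\eps^{2m}+\eps^{6m-2}\Delta_{s'}\\
+\eps^{3m}\big(ijB^1+B^y\partial_Z\big)+\eps^{6m-1}B^x\cdot\nabla_s .
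\end{multline*}
So the coefficients of each $Q_j$, $j\geq1$, are smooth in $\eps$ up to $\eps=0$. Their Taylor coefficients at $\eps=0$ are polynomials in $(s,Y)$, or in $(s,Z)$. Their $\eps$-derivatives grow at most polynomially in these variables while $(x,y)$ stays near $0$.

We shall solve the equations in the spaces
$$\cM_1=\big\{G(s)\,(pA+qA')\big\},\qquad \cM_j=\big\{G(s)\,p\,e^{-\kappa_jZ}\big\}\quad(j\geq3),$$
where $p,q$ are complex polynomials in $(s,Y)$, respectively $(s,Z)$. These spaces are stable under differential operators with polynomial coefficients.

\begin{lem}
\label{ode}
Let $j\geq1$ be odd, let $f\in\cM_j$, and let $c$ be a polynomial in $s$. There is a unique $v\in\cM_j$ such that $L_jv=f$ and $v(s,0)=c(s)G(s)$.
\end{lem}

\begin{proof}
The decaying solutions of $L_jv=0$ are the multiples of $A$, respectively $e^{-\kappa_jZ}$, and these functions equal $1$ at $0$. So it is enough to show that $L_j$ maps $\cM_j$ onto itself. Primes denote derivatives in $Y$ or $Z$.

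For $j\geq3$ we have $L_j(pe^{-\kappa_jZ})=(p''-2\kappa_jp')e^{-\kappa_jZ}$, and every polynomial is of the form $p''-2\kappa_jp'$. For $j=1$, (\ref{airy}) gives
$$L_1(pA+qA')=\big(p''+2(2Y-\mu)q'+2q\big)A+(2p'+q'')A' .$$
This equals $gA+hA'$ as soon as
$$2(2Y-\mu)q'+2q-\tfrac12q'''=g-\tfrac12h',\qquad 2p'=h-q''.$$
The operator acting on $q$ sends $Y^l$ to $(4l+2)Y^l$ plus terms of lower degree, so it is bijective on polynomials. We solve for $q$, then for $p$.
\end{proof}

We look for the solution and the boundary in the form
\begin{gather}
\label{ansatzU}
U=2\re\Big[e^{i\phi}\big(G(s)A(Y)+\eps^{m-1}v_1(s,Y)\big)+\delta\sum_{j\geq3\text{ odd}}e^{ij\phi}v_j(s,Z)\Big],\\
\label{ansatzeta}
\eta=\lambda^{-1}\delta\,\zeta,\qquad \zeta=2\re\big(e^{2i\phi}b(s)\big).
\end{gather}
Treat $\phi$ and $s$ as independent variables, and write $D=\lambda^{-1}\partial_{x_1}=\partial_\phi+\eps^{3m-1}\partial_{s_1}$. Since $\lambda\delta=\eps^{-m-1}$, formula (\ref{Neta}) becomes $\cN_\eta U=\lambda\delta\,\cR$, with
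\begin{multline}
\label{R}
\cR=2\re\Big[e^{i\phi}\big(\eps^{1-m}GA'+\partial_Yv_1\big)+\sum_{j\geq3}e^{ij\phi}\partial_Zv_j\Big]\\
-(1-y)^{-2}D\zeta\,DU-\eps^{6m-2}\nabla_{s'}\zeta\cdot\nabla_{s'}U .
\end{multline}
After differentiation, the right-hand side is evaluated at
\begin{equation}
\label{points}
Z=\eps^{2m-1}\zeta,\qquad Y=\eps^{3m-1}\zeta,\qquad y=\eps^{5m-1}\zeta .
\end{equation}
Because $A'(0)=0$, the factor $\eps^{1-m}A'(\eps^{3m-1}\zeta)$ is $\eps^{2m}\zeta$ times a smooth function of $\eps^{3m-1}\zeta$. Thus $\cR$ contains no negative power of $\eps$.

\begin{lem}
\label{formal}
There are formal series $b=\sum_{l\geq0}\eps^lb_l$ and $v_j=\sum_{l\geq0}\eps^lv_{j,l}$, $j\geq1$ odd, with $b_l$ polynomial in $s$ and $v_{j,l}\in\cM_j$, such that
\begin{gather}
\label{f1}
L_1v_1+Q_1(GA+\eps^{m-1}v_1)=0,\\
\label{fj}
(L_j+\eps Q_j)v_j=0\quad(j\geq3),\\
\label{fR}
\cR=0
\end{gather}
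as formal power series in $\eps$. For each $l$, only finitely many $v_{j,l}$ are nonzero.
\end{lem}

\begin{proof}
Since $m\geq2$, the coefficient of $\eps^l$ in (\ref{f1}) prescribes $L_1v_{1,l}\in\cM_1$ in terms of the $v_{1,l'}$, $l'<l$. We solve these equations once and for all by Lemma \ref{ode}, with $v_{1,l}(s,0)=0$.

In the same way, for $j\geq3$, (\ref{fj}) has a unique solution with given traces $v_{j,l}(s,0)=c_{j,l}(s)G(s)$, the $c_{j,l}$ being polynomials. The difference $v_{j,l}-c_{j,l}Ge^{-\kappa_jZ}$ depends only on the $c_{j,l'}$ with $l'<l$, and it vanishes if they all do. It remains to choose the $b_l$ and $c_{j,l}$ so that (\ref{fR}) holds. We do so by induction on $l$.

The expression $\cR$ is real and linear in $U$. The function $U$ contains only odd harmonics in $\phi$, and $\zeta$ only even ones. Every derivative of an element of $\cM_j$, restricted to $Y=0$ or $Z=0$, is a polynomial times $G$. Therefore the coefficient of $\eps^l$ in $\cR$ has the form
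$$G(s)\cdot2\re\sum_{j\geq1\text{ odd}}e^{ij\phi}\,r_{j,l}(s),$$
where the $r_{j,l}$ are polynomials.

By (\ref{ansatzU}), (\ref{R}) and (\ref{points}), the unknowns $b$ and $v_j$, $j\geq3$, always come with a positive power of $\eps$, except in two terms. The first is $\partial_Zv_j(s,0)$, through which $c_{j,l}$ contributes $-\kappa_jc_{j,l}$ to $r_{j,l}$. The second is $-\partial_\phi\zeta\;\partial_\phi(2G\cos\phi)$, through which $b_l$ contributes
$$2G\,\big(b_le^{2i\phi}-\overline{b_l}e^{-2i\phi}\big)\big(e^{i\phi}-e^{-i\phi}\big)=G\cdot2\re\big(2b_le^{3i\phi}-2b_le^{i\phi}\big).$$
Hence
\begin{align*}
r_{1,l}&=-2b_l+\tilde r_{1,l},\\
r_{3,l}&=-\kappa_3c_{3,l}+2b_l+\tilde r_{3,l},\\
r_{j,l}&=-\kappa_jc_{j,l}+\tilde r_{j,l}\qquad(j\geq5).
\end{align*}
The polynomials $\tilde r_{j,l}$ depend only on $v_1$ and on the unknowns of index smaller than $l$. By the induction hypothesis, only finitely many of them are nonzero. The first equation $r_{1,l}=0$ determines $b_l$, and the others determine the $c_{j,l}$.
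\end{proof}

Note that no solvability condition arises. The defect of the prescribed profile in the Neumann condition is absorbed, at every order, by the shape of the boundary. We now truncate the series.

\begin{lem}
\label{well}
Let $x^0\in\RR^{d-1}$ be close to $0$, and let $0<\alpha<2/3$ and $N\geq1$. There exist a number $k\geq N$, a real function $\eta\in C_0^\infty(\{|x-x^0|<1/N\})$, and a real function $u$, smooth on $\{y\geq\eta(x)\}$ and supported in $\{|x-x^0|+|y|<1/N\}$, such that
$$\|\eta\|_{C^{1,\alpha}}\leq\frac1N,\qquad\cN_\eta u=0,\qquad\|(\Delta_w+k^2)u\|_{L^2(y>\eta)}<k^{-N}\|u\|_{L^2(y>\eta)} .$$
\end{lem}

\begin{proof}
A translation in $x$ only changes $w$, $B^x$ and $B^y$, so we may assume $x^0=0$. Choose $m\geq2$ with $2m-1>3m\alpha$, and set $M=3m(N+6)+d$. Define $U$ and $\zeta$ by (\ref{ansatzU}) and (\ref{ansatzeta}), keeping only the terms of index $l\leq M$ in the series of Lemma \ref{formal}. These are finite sums. Below, $\eps$ is small and the constants do not depend on it.

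Let $\rho=|\log\eps|$, and let $\theta\in C_0^\infty(]-1,1[)$ be equal to $1$ on $[-\frac12,\frac12]$. We take
$$\eta=\lambda^{-1}\delta\;\theta\Big(\frac{|s|}{2\rho}\Big)\zeta ,$$
which agrees with (\ref{ansatzeta}) for $|s|\leq\rho$. On the support of $\eta$ each polynomial in $s$ is $O(\rho^C)$, and each $x$-derivative costs at most a factor $\lambda$. So
\begin{equation}
\label{etabound}
\|\eta\|_{C^l}\leq C_l\,\lambda^{l-1}\delta\rho^C\qquad(l\geq0).
\end{equation}
In particular $|\eta|\leq1/\lambda$. By interpolation,
$$\|\eta\|_{C^{1,\alpha}}\leq C\eps^{2m-1-3m\alpha}\rho^C\longrightarrow0 .$$

We next estimate the errors in the region $\{|s|\leq\rho,\ y\geq\eta,\ Y\leq\rho\}$. There $Y\geq-1$ and $Z\geq-1$, so the elements of $\cM_j$ are bounded. By (\ref{f1}) and (\ref{fj}), the functions
$$(L_1+\eps^{m-1}Q_1)(GA+\eps^{m-1}v_1)\qquad\text{and}\qquad(L_j+\eps Q_j)v_j$$
have vanishing Taylor coefficients in $\eps$ up to order $M$. Taylor's formula, the growth bounds on the coefficients of the $Q_j$, and (\ref{int1}), (\ref{intj}) give
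\begin{equation}
\label{errint}
|(\Delta_w+k^2)U|\leq C\lambda^2\eps^{M+1}.
\end{equation}
Likewise, the Taylor coefficients of $\cR$ of order at most $M$ involve only terms that we have kept, so they vanish by (\ref{fR}). For $|s|\leq\rho$, and for all values of the parameter between $0$ and $\eps$, the points (\ref{points}) stay near $0$. Each derivative of $\cR$ in $(\eps,s,\phi)$ is therefore $O(\rho^C)$. Applying Taylor's formula to $\cR$ and to its derivatives in $(s,\phi)$, we obtain
\begin{equation}
\label{errbd}
|\partial_x^\gamma(\cN_\eta U)|\leq C\lambda^{1+|\gamma|}\eps^{M+1}\rho^C,\qquad|\gamma|\leq2,\quad|s|\leq\rho.
\end{equation}

Set $\tilde u=\theta(|s|/\rho)\,\theta(Y/\rho)\,U$ on $\{y\geq\eta\}$. Where the cutoff is not constant, either $|s|\geq\rho/2$ or $Y\geq\rho/2$. By the decay of $G$, of $A$ and $A'$, and of $e^{-\kappa_jZ}$, the function $U$ and its derivatives are there smaller than any power of $\eps$. With $g=\cN_\eta\tilde u$, (\ref{errint}) and (\ref{errbd}) thus yield
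$$\|(\Delta_w+k^2)\tilde u\|_{L^\infty}\leq C\lambda^2\eps^M,\qquad\|g\|_{C^2}\leq C\lambda^3\eps^M .$$
To obtain the exact boundary condition, we put
$$u=\tilde u-\theta(Y/\rho)\,\frac{y-\eta(x)}{J(x)}\,g(x),\qquad J=1+\frac{(\partial_{x_1}\eta)^2}{(1-\eta)^2}+|\nabla_{x'}\eta|^2 .$$
For any function $h(x)$ we have $\cN_\eta\big((y-\eta)h\big)=Jh$. Since $\theta(Y/\rho)=1$ near the boundary, it follows that $\cN_\eta u=0$. By (\ref{etabound}), the factor multiplying $g$ is bounded and has $C^2$ norm $O(\lambda^2)$. Hence
\begin{equation}
\label{upper}
\|(\Delta_w+k^2)u\|_{L^2(y>\eta)}\leq C\lambda^5\eps^M .
\end{equation}

On $\{|s|\leq1,\ 1\leq Y\leq2\}$ we have $u=2\cos(\lambda x_1)G(s)A(Y)+o(1)$ uniformly. As $\lambda\eps\to+\infty$, this gives
\begin{equation}
\label{lower}
\|u\|_{L^2(y>\eta)}\geq c\,\eps^{(d-1)/2}\lambda^{-1/3}.
\end{equation}
Since $k\sim\lambda$ and $\eps^M=\lambda^{-N-6}\eps^d$, the quotient of (\ref{upper}) by (\ref{lower}) is $o(k^{-N})$. The supports of $\eta$ and $u$ have diameter $O(\eps\rho)$. The lemma follows by taking $\eps$ small.
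\end{proof}

We can now prove Theorem \ref{main}. We do so for $\Delta_w$, with $w$ smooth and positive near $p$; the theorem is the case $w=1$.

The first step is to make the boundary cylindrical near $p$. After a rigid motion, $p=0$ and $\Omega_0$ is given near $0$ by $X_d>\gamma_0(X')$, where $X'=(X_1,\dots,X_{d-1})$, $\gamma_0(0)=0$ and $\nabla\gamma_0(0)=0$. Let $\gamma_1(X')=1-\sqrt{1-X_1^2}$. Fix a small $r_0<\kappa/2$, and set, for $r\ll r_0$,
$$\Phi_1(X)=\Big(X',\ X_d+\theta(X_d/r_0)\,\theta(|X'|/r)\,(\gamma_1-\gamma_0)(X')\Big).$$
Since $\gamma_1-\gamma_0$ vanishes to second order at $0$, we have $\|\Phi_1-{\rm Id}\|_{C^{1,\beta}}=O(r^{1-\beta})$. We fix $r$ so that $\Phi_1$ is a smooth diffeomorphism and this norm is less than $\kappa/2$. Near $0$, the domain $\Phi_1(\Omega_0)$ is $\{y>0\}$ in the coordinates (\ref{chart}).

The second step is to place the wells. For $n\geq n_0$, we apply Lemma \ref{well} successively, with
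$$x^0=(2^{-n},0),\qquad\alpha=\max\Big(\beta,\ \frac23-\frac1n\Big),\qquad N=2^{n+2}+k_{n-1},$$
where $k_{n_0-1}=0$. This gives $k_n$, $\eta_n$ and $u_n$. The balls $\{|x-(2^{-n},0)|\leq2^{-n-2}\}$ are pairwise disjoint, and the series
\begin{equation}
\label{sum}
\eta=\sum_{n\geq n_0}\eta_n
\end{equation}
converges in $C^{1,\alpha}$ for every $\alpha<2/3$. Its sum is smooth away from $0$ and vanishes at $0$, and $\|\eta\|_{C^{1,\beta}}=O(2^{-n_0})$.

Fix a small $r_1>0$. Let $\Phi_2$ be the map $(x,y)\mapsto(x,\,y+\theta(y/r_1)\eta(x))$, extended by the identity. For $n_0$ large, $\Phi=\Phi_2\circ\Phi_1$ is a diffeomorphism which fixes $p$, is the identity outside $B(p,\kappa)$, and satisfies (\ref{Phi}). Near $p$, the domain $\Omega=\Phi(\Omega_0)$ is $\{y>\eta(x)\}$. Near the support of $u_n$ we have $\eta=\eta_n$, so $\partial_\nu u_n=0$ on $\partial\Omega$. After normalizing $u_n$, we get
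$$\|(\Delta_w+k_n^2)u_n\|_{L^2(\Omega)}\leq k_n^{-2^n},$$
which gives (\ref{equation}) and (\ref{norms}). Theorem \ref{main} is proved.

For Theorem \ref{maxwell}, let $(\varrho,\vartheta,z)$ be cylindrical coordinates in $\RR^3$. We apply what precedes in the plane $(\varrho,z)$, with $\Omega_0$ the exterior of the unit disc, $p=(1,0)$, $w=1/\varrho$ and $\kappa$ small. Let $K$ be obtained by rotating the half $\{\varrho\geq0\}$ of the perturbed disc about the $z$-axis. It has the stated regularity, and it is star-shaped because its normal is close to the radial direction. Set
$$H_n=(2\pi)^{-1/2}\,u_n(\varrho,z)\,\nabla\vartheta,\qquad E_n=\frac{i}{k_n}\curl H_n .$$
Both fields are divergence-free, and $\nu\cdot H_n=0$. For a function $u(\varrho,z)$ one has $\|u\nabla\vartheta\|^2_{L^2}=2\pi\int u^2w\,d\varrho\,dz$ and
$$\nu\times\curl(u\nabla\vartheta)=-(\partial_\nu u)\nabla\vartheta,\qquad\curl\curl(u\nabla\vartheta)=-(\Delta_wu)\nabla\vartheta .$$
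Hence $\|H_n\|_{L^2}=1$, $\nu\times E_n=0$, and
$$\|\curl E_n-ik_nH_n\|_{L^2}=k_n^{-1}\|(\Delta_w+k_n^2)u_n\|_{L^2(w\,d\varrho\,dz)}=O(k_n^{-N})$$
for every $N$. This proves Theorem \ref{maxwell}.

\begin{remark}
The leading term of the well is explicit. By (\ref{f1}), $L_1v_{1,0}=-2i(\partial_{s_1}G)A$. Integrating against $A$ on $]0,+\infty[$ gives $\partial_Yv_{1,0}(s,0)=-4is_1G\int_0^\infty A^2$. Hence $b_0=-2is_1\int_0^\infty A^2$, and to leading order
$$\eta(x)=4\Big(\int_0^\infty A^2\Big)\,\frac{x_1}{\eps^2}\,\frac{\sin(2\lambda x_1)}{\lambda^{5/3}} .$$
This is a Bragg grating whose amplitude changes sign at the centre of the quasi-mode. Its height $\lambda^{-5/3}$, at the wavelength $\lambda^{-1}$, accounts for the regularity $C^{1,2/3-}$.
\end{remark}

\end{document}
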